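# Close C\*-algebras have the same Hilbert modules but need not be isomorphic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Perera, Toms, White and Winter proved that C\*-algebras at complete Kadison–Kastler distance less than $1/42$ have isomorphic scaled Cuntz semigroups. We replace $1/42$ by the optimal constant $1$ for non-degenerate subalgebras, in particular for algebras with a common unit, and by $1/\sqrt2$ in general. We also lift the isomorphism to the finer monoid of isomorphism classes of countably generated Hilbert modules, and we remove the stable rank hypothesis from their theorem on stability. Finally, we show that the conclusion cannot be strengthened to isomorphism of the algebras: there is a simple separable unital exact C\*-algebra that is a limit, in the complete distance, of simple separable unital non-exact ones.

## 1. Introduction

For C\*-subalgebras $A,B$ of a C\*-algebra $C$, let $d(A,B)$ be the Hausdorff distance between their closed unit balls [KK], and put
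$$d_{cb}(A,B)=\sup_n d(M_n(A),M_n(B)).$$
Always $d\le d_{cb}\le1$. We call $A$ *non-degenerate in $C$* if it contains an approximate unit of $C$.

We write $\mathrm{Cu}(A)$ for the Cuntz semigroup and $\langle a\rangle$ for the class of $a\in(A\otimes\mathcal K)_+$. The *scale* $\Sigma(A)$ consists of the suprema of increasing sequences of classes of elements of $A_+$.

Let $\mathrm{Hilb}(A)$ be the monoid of unitary isomorphism classes of countably generated Hilbert $A$-modules. There is a canonical surjection $\mathrm{Hilb}(A)\to\mathrm{Cu}(A)$. It is bijective when $A$ has stable rank one [CEI], but not in general, even for stably finite $A$ [BC].

### Previous results

1. Perera, Toms, White and Winter [PTWW] proved that $d_{cb}(A,B)<1/42$ implies $(\mathrm{Cu}(A),\Sigma(A))\cong(\mathrm{Cu}(B),\Sigma(B))$. This followed Khoshkam's theorem for K-theory [Kh]. To my knowledge, neither the constant nor the invariant has been improved for general C\*-algebras. In a special case, Brown [Br] showed that σ-unital hereditary subalgebras whose open projections are at distance less than $1$ are isomorphic.

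2. Also by [PTWW], if $A,B$ are σ-unital, $A$ is stable, $d(A,B)<1/252$, and one of them has stable rank one, then $B$ is stable.

3. A recent preprint of OpenAI [O1] solves Kadison's similarity problem with a universal constant. This bounds $d_{cb}$ by a universal multiple of $d$ (compare [PTWW, §4]), so that (1), and likewise Theorem A below, applies whenever $d$ is small enough. Our proofs do not use [O1].

4. Sufficiently close algebras are isomorphic if one is separable and nuclear [CSSWW], or if both are von Neumann algebras [O2]. Choi and Christensen [CC] found arbitrarily close non-isomorphic C\*-algebras, which are non-separable. The preprint [O3] constructs arbitrarily close separable C\*-algebras that are not unitarily conjugate, but explicitly makes no assertion of abstract non-isomorphism. Whether exactness passes to completely close algebras is asked in [CSSW] and [PTWW, §5].

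### New results

**Theorem A.** *Let $A,B\subset C$ be C\*-algebras satisfying one of the following conditions.*

* **(I)** *$A$ and $B$ are non-degenerate in $C$, and $d_{cb}(A,B)<1$.*
* **(II)** *$d_{cb}(A,B)<1/\sqrt2$.*

*Then there is a monoid isomorphism $\mathrm{Hilb}(A)\to\mathrm{Hilb}(B)$ that descends to an isomorphism $(\mathrm{Cu}(A),\Sigma(A))\to(\mathrm{Cu}(B),\Sigma(B))$.*

*The constant in (I) is optimal. The constant in (II) cannot be replaced by any number larger than $\sqrt3/2$.*

**Theorem B.** *Let $A,B\subset C$, with $A$ stable and $B$ σ-unital. Suppose that $d(A,B)<(\sqrt5-1)/2$, or that $A$ is non-degenerate in $C$ and $d(A,B)<1$. Then $B$ is stable.*

**Theorem C.** *There are separable simple purely infinite C\*-algebras $A_t$, $0\le t\le\frac12$, acting on one separable Hilbert space and containing its identity operator, such that*
$$d_{cb}(A_0,A_t)\le7t,$$
*$A_0$ is exact, and $A_t$ is not exact for any $t>0$. In particular, for $t>0$ the algebra $A_t$ is neither isomorphic nor Morita equivalent to $A_0$, and does not embed in $A_0$.*

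The proof of Theorem A differs from that in [PTWW]. We encode Hilbert modules as projections in an algebra of infinite matrices, whose formation does not increase the complete distance. We transfer these projections in the spirit of [Kh], and then recover the Cuntz order from fields of Hilbert modules over $\mathbb N\cup\{\infty\}$.

We do not determine the best constant in (II). Nor do we decide whether $\mathcal Z$-stability passes to close algebras [STW, Problem XCIX].

**Conventions.** Tensor products are minimal. The algebra $\tilde A$ is $A$ with a new unit adjoined. The symbol $\sim$ denotes Murray–von Neumann equivalence, and $\precsim$ denotes Cuntz subequivalence. We identify $A$ with $A\otimes e_{11}\subset A\otimes\mathcal K$.

## 2. Two facts about the distance

**Lemma 2.1.** *For $A,B\subset C$ we have $d(A^{**},B^{**})=d(A,B)$, where the first distance is computed in $C^{**}$.*

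*Proof.* By the Hahn–Banach theorem, the distance from $x\in C$ to the unit ball of $B$ is
$$\sup\{\operatorname{Re}\varphi(x)-\|\varphi|_B\|:\varphi\in C^*,\ \|\varphi\|\le1\}.$$
The same formula gives the distance from $x\in C^{**}$ to the unit ball of $B^{**}$, since the sum of that ball and a closed ball of $C^{**}$ is convex and weak\* compact. Hence both distances in the statement equal $\sup_{\|\varphi\|\le1}\big|\|\varphi|_A\|-\|\varphi|_B\|\big|$. ∎

By weak\* compactness, distances to the unit ball of $B^{**}$ are attained.

**Lemma 2.2.** *Let $A,B\subset C$, and let $J$ be an ideal of $C$ with quotient map $\pi$. If $A\cap J$ and $B\cap J$ are non-degenerate in $J$, then*
$$d_{cb}(A,B)=\max\{d_{cb}(A\cap J,B\cap J),\ d_{cb}(\pi(A),\pi(B))\}.$$

*Proof.* The unit of $J^{**}$ is also the unit of $(A\cap J)^{**}$. So the decomposition $C^{**}=J^{**}\oplus(C/J)^{**}$ restricts to $A^{**}=(A\cap J)^{**}\oplus\pi(A)^{**}$. The same holds for $B$. Apply Lemma 2.1 at each matrix level. ∎

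## 3. Adjacent projections

Call two projections $p,q$ *adjacent* if $\|p-q\|<1/\sqrt2$. In a unital algebra, put $s_p=2p-1$. Then
$$\operatorname{Re}(s_ps_q)=1-2(p-q)^2.$$
Thus $p$ and $q$ are adjacent exactly when $\operatorname{Re}(s_ps_q)$ is positive and invertible. Recall that an element whose real part is positive and invertible is itself invertible.

**Lemma 3.1.** *Let $S$ be a C\*-subalgebra of a unital C\*-algebra $C$, and let $p\in C$ be a projection.*

(a) *If projections $q,q'\in S$ are both adjacent to $p$, then $q\sim q'$ in $S$.*

(b) *If $\operatorname{Re}(s_p(2h-1))\ge\delta1$ for some self-adjoint $h\in S$ and some $\delta>0$, then $p$ is adjacent to a projection in $S$.*

*Proof.* (a) The element $x=s_q+s_{q'}\in S+\mathbb C1$ is invertible, because $\operatorname{Re}(s_px)$ is positive and invertible. Also $xq=q'x$. The unitary $u=x|x|^{-1}$ therefore conjugates $q$ to $q'$, and $uq\in S$.

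(b) Put $s=s_p$ and $k=2h-1$. Then $k$ is invertible, so $q=\chi_{(1/2,\infty)}(h)$ belongs to $S$. With $y_\lambda=(k^2+\lambda^2)^{-1}$ we have
$$s_q=\operatorname{sign}(k)=\frac2\pi\int_0^\infty ky_\lambda\,d\lambda .$$
Moreover
$$sky_\lambda+y_\lambda ks=y_\lambda\big[k(sk+ks)k+\lambda^2(sk+ks)\big]y_\lambda\ge2\delta y_\lambda .$$
Integrating gives $\operatorname{Re}(ss_q)\ge\delta|k|^{-1}$. ∎

**Proposition 3.2.** *Let $R,S\subset C$. Suppose that either*

(i) *$C$ is unital, $1_C\in R\cap S$ and $d(R,S)<1$; or*

(ii) *$d(R,S)<1/\sqrt2$.*

*Then every projection $p\in R$ is adjacent to a projection in $S$.*

*Proof.* (i) Choose a self-adjoint $k\in S$ with $\|s_p-k\|<1$. Then $\|1-s_pk\|<1$, and Lemma 3.1(b) applies to $h=(1+k)/2$.

(ii) We may assume that $C$ is unital. We first find an adjacent projection in $S^{**}$, by an estimate of Davis–Kahan type.

Put $\gamma=d(R,S)$. Let $e,f$ be the units of $R^{**},S^{**}$, and let $p'=e-p$. By Lemma 2.1, $f$ is within $\gamma$ of $R^{**}$, so $\|(1-e)f\|\le\gamma$. By the same lemma there is a self-adjoint $b\in S^{**}$ such that $\Delta=p-p'-b$ has norm at most $\gamma$.

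Let $q=\chi_{(0,\infty)}(b)\in S^{**}$. Then
$$(1-q)\Delta p=(1-b)(1-q)p,\qquad q\Delta p'=-(1+b)qp'.$$
We have $1-b\ge1$ on the range of $1-q$, and $1+b\ge1$ on the range of $q$. Hence $\|(1-q)p\|\le\gamma$ and $\|qp'\|\le\gamma$. Since $q\le f$, it follows that
$$\|q(1-p)q\|\le\|qp'q\|+\|q(1-e)q\|\le2\gamma^2<1 .$$
So $qpq$ is invertible in $qC^{**}q$. Its non-zero spectrum equals that of $pqp$, which lies in $[1-\gamma^2,1]$. Therefore $\|(1-p)q\|\le\gamma$, and
$$\|p-q\|=\max\{\|(1-q)p\|,\|(1-p)q\|\}\le\gamma .$$
Thus $\operatorname{Re}(s_ps_q)\ge1-2\gamma^2>0$.

Now consider the convex set $\{\operatorname{Re}(s_p(2h-1)):h=h^*\in S\}$. Suppose that it misses the open cone of positive invertible elements of $C$. By the Hahn–Banach theorem, some state $\varphi$ of $C$ is non-positive on it. By weak\* density, $\varphi(\operatorname{Re}(s_ps_q))\le0$, a contradiction. So Lemma 3.1(b) applies. ∎

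## 4. Hilbert modules as projections

Represent $A$ faithfully on a Hilbert space $H$. Let $1_n$ be the projection of $H\otimes\ell^2$ onto the first $n$ coordinates, and define
$$\mathcal R(A)=\{x\in B(H\otimes\ell^2):\ x1_n,\ 1_nx\in A\otimes\mathcal K\text{ for all }n\}.$$
If $A$ is unital, this is the multiplier algebra $M(A\otimes\mathcal K)$. In general it is the ideal of $\mathcal R(\tilde A)=\mathcal L(\ell^2(\tilde A))$ consisting of the matrices with all entries in $A$. Equivalently, it is the kernel of the scalar part map $\mathcal R(\tilde A)\to B(\ell^2)$.

A \*-homomorphism acts entrywise on these algebras, and an inclusion $A\subset C$ gives an inclusion $\mathcal R(A)\subset\mathcal R(C)$. A fixed unitary $\ell^2\oplus\ell^2\cong\ell^2$ identifies $M_2(\mathcal R(A))$ with $\mathcal R(A)$, so we can form direct sums inside $\mathcal R(A)$.

**Lemma 4.1.** *For $A,B\subset C$ we have $d(\mathcal R(A),\mathcal R(B))\le d_{cb}(A,B)$.*

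*Proof.* Let $x\in\mathcal R(A)$ be a contraction, let $\gamma>d_{cb}(A,B)$, and let $\eta>0$.

The sequence $(1_n)$ is an approximate unit of the ideal $\tilde A\otimes\mathcal K$ of $\mathcal R(\tilde A)$. So the convex hull of each of its tails contains elements that commute with $x$ as closely as we wish [Ar]. Put $e_0=0$, and choose such convex combinations $e_1,e_2,\dots$ with $e_k\ge1_k$ and $e_{k+1}e_k=e_k$. Make the commutators so small that the elements $g_k=(e_k-e_{k-1})^{1/2}$ satisfy $\sum_k\|[g_k,x]\|<\eta$.

The $g_k$ are finitely supported diagonal scalar matrices. They satisfy $\sum_kg_k^2=1$ strongly, and $g_k1_n=0$ for $k>n$. In particular $\|x-\sum_kg_kxg_k\|<\eta$.

Choose $m_k$ with $g_k1_{m_k}=g_k$, and contractions $y_k\in M_{m_k}(B)$ with $\|y_k-1_{m_k}x1_{m_k}\|<\gamma$. The map $(z_k)\mapsto\sum_kg_kz_kg_k$ is unital and completely positive on bounded sequences. Hence $y=\sum_kg_ky_kg_k$ is a contraction with $\|x-y\|\le\gamma+\eta$. Each $y1_n$ and each $1_ny$ is a finite matrix over $B$, so $y\in\mathcal R(B)$. The lemma follows by symmetry. ∎

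For a projection $p\in\mathcal R(A)$, the module $E_p=p\,\ell^2(\tilde A)\subset\ell^2(A)$ is a countably generated Hilbert $A$-module.

Conversely, let $E$ be a countably generated Hilbert $A$-module. Kasparov's stabilisation theorem, applied over $\tilde A$, gives $E\cong p\,\ell^2(\tilde A)$ for a projection $p\in\mathcal R(\tilde A)$. The entries of $p$ are inner products of elements of $E$, so $p\in\mathcal R(A)$. Since $\mathcal R(A)$ is an ideal, $E_p\cong E_{p'}$ if and only if $p\sim p'$ in $\mathcal R(A)$. Thus, as monoids,
$$\mathrm{Hilb}(A)=\{\text{projections in }\mathcal R(A)\}/\!\sim. \tag{4.1}$$

For $a,b\in(A\otimes\mathcal K)_+$, write $a\approx b$ if $\overline{a\ell^2(A)}\cong\overline{b\ell^2(A)}$. We use two standard facts.

* **(F1)** [ORT, §4] We have $a\approx b$ if and only if there is $z\in A\otimes\mathcal K$ such that $z^*z$ and $zz^*$ generate the same hereditary subalgebras as $a$ and $b$, respectively. In particular, $\approx$ passes to quotients and implies Cuntz equivalence.
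* **(F2)** (Rørdam's lemma; see [APT].) If $a\precsim b$ and $\varepsilon>0$, then $(a-\varepsilon)_+=x^*x$ for some $x$ such that $xx^*$ lies in the hereditary subalgebra generated by $b$.

Let $w=\operatorname{diag}(2^{-1},2^{-2},\dots)$. For a projection $p\in\mathcal R(A)$ we have $pwp\in A\otimes\mathcal K$ and $\overline{pwp\,\ell^2(A)}=E_p$. The canonical surjection $\mathrm{Hilb}(A)\to\mathrm{Cu}(A)$ is therefore
$$[p]\mapsto\langle p\rangle:=\langle pwp\rangle .$$

The next lemma expresses the Cuntz order using only isomorphism of modules. Put $cA=C(\mathbb N\cup\{\infty\},A)$. For $P\in\mathcal R(cA)$, let $P(n)\in\mathcal R(A)$ denote its evaluation at $n\le\infty$.

**Lemma 4.2.** *For projections $p,p'\in\mathcal R(A)$, we have $\langle p\rangle\le\langle p'\rangle$ if and only if there is a projection $P\in\mathcal R(cA)$ with $P(\infty)\sim p$ and $P(n)\sim p'$ for all $n\in\mathbb N$.*

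*Proof.* Put $a=pwp$ and $b=p'wp'$.

Suppose that $P$ exists. As $PwP\in cA\otimes\mathcal K$, the elements $P(n)wP(n)$ converge in norm to $P(\infty)wP(\infty)$. Each term is Cuntz equivalent to $b$, and the limit is Cuntz equivalent to $a$. Hence $a\precsim b$.

Conversely, suppose that $a\precsim b$. Choose $x_n$ as in (F2) for $\varepsilon=1/n$, and put
$$z_n=\begin{pmatrix}x_n&b/n\\0&0\end{pmatrix}\in M_2(A\otimes\mathcal K)\cong A\otimes\mathcal K .$$
Then $z_n^*z_n\to a\oplus0$. The element $z_nz_n^*=(x_nx_n^*+b^2/n^2)\oplus0$ generates the same hereditary subalgebra as $b\oplus0$. So $h(n)=z_n^*z_n$ defines $h\in(cA\otimes\mathcal K)_+$ with $h(n)\approx b$ for $n\in\mathbb N$ and $h(\infty)\approx a$.

By (4.1) there is a projection $P\in\mathcal R(cA)$ with $PwP\approx h$. By (F1), $P(n)wP(n)\approx h(n)$ for all $n\le\infty$. This is the required projection. ∎

## 5. Proof of Theorem A

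Each of (I) and (II) passes to the pair $cA,cB\subset cC$, since eventually constant sequences are dense. Condition (I) also passes to $\tilde A,\tilde B\subset\tilde C$, by Lemma 2.2 with $J=C$.

**Step 1: every projection $p\in\mathcal R(A)$ is adjacent to one in $\mathcal R(B)$, and vice versa.**

Under (II), this follows from Lemma 4.1 and Proposition 3.2(ii).

Under (I), Lemma 4.1 gives $d(\mathcal R(\tilde A),\mathcal R(\tilde B))<1$. By Proposition 3.2(i), $p$ is adjacent to some projection $q\in\mathcal R(\tilde B)$. The scalar part of $p$ is zero, so the scalar part of $q$ is a projection of norm less than $1$. Hence $q\in\mathcal R(B)$.

**Step 2: Hilbert modules.**

For a projection $p\in\mathcal R(A)$, put $\Phi(p)=[q]\in\mathrm{Hilb}(B)$, where $q\in\mathcal R(B)$ is adjacent to $p$. By Lemma 3.1(a), this does not depend on $q$. Clearly $\Phi(0)=0$ and $\Phi(p\oplus p')=\Phi(p)+\Phi(p')$.

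Adjacency is an open condition, so $\Phi$ is constant along norm-continuous paths of projections. If $p\sim p'$, the usual rotation joins $p\oplus0$ to $0\oplus p'$, whence $\Phi(p)=\Phi(p')$.

So $\Phi$ defines a homomorphism $\mathrm{Hilb}(A)\to\mathrm{Hilb}(B)$. Since adjacency is symmetric, interchanging $A$ and $B$ gives its inverse.

**Step 3: the Cuntz order.**

Let $p,p'\in\mathcal R(A)$ be adjacent to $q,q'\in\mathcal R(B)$, respectively, and suppose that $\langle p\rangle\le\langle p'\rangle$. Take $P$ as in Lemma 4.2. By Step 1 for $cA$ and $cB$, there is a projection $Q\in\mathcal R(cB)$ adjacent to $P$.

Each $Q(n)$ is adjacent to $P(n)$. By Step 2, $Q(\infty)\sim q$ and $Q(n)\sim q'$ for $n\in\mathbb N$. Lemma 4.2 gives $\langle q\rangle\le\langle q'\rangle$. The converse implication holds by symmetry.

Thus $\Phi$ descends to an isomorphism of ordered monoids $\mathrm{Cu}(A)\to\mathrm{Cu}(B)$. It preserves suprema and the relation $\ll$, as these are determined by the order.

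**Step 4: the scale.**

For $a\in(A\otimes\mathcal K)_+$, (F2) and the identity $\langle a\rangle=\sup_{\varepsilon>0}\langle(a-\varepsilon)_+\rangle$ show that the following are equivalent:

* $\langle a\rangle\in\Sigma(A)$;
* for each $\varepsilon>0$, $(a-\varepsilon)_+$ is Cuntz below an element of $A_+$;
* $a\precsim1_{\tilde A}$ in $\tilde A\otimes\mathcal K$.

In particular, scales are closed under suprema of increasing sequences. By symmetry, it suffices to prove the following: if $p\in\mathcal R(A)$ satisfies $E_p\cong\overline{aA}$ for some $a\in A_+$, and $q\in\mathcal R(B)$ is adjacent to $p$, then $\langle q\rangle\in\Sigma(B)$.

Under (I), apply Step 3 to $\tilde A$ and $\tilde B$, with $p'=q'=1_1$. It gives $qwq\precsim1_{\tilde B}$, as required.

Under (II), choose $\gamma<1/\sqrt2$ larger than both $d_{cb}(A,B)$ and $\|p-q\|$. Put $\delta=\sqrt{1-\gamma^2}-\gamma>0$.

Let $u_i\in A$ be the image of the $i$th column of $p$ under the isomorphism $E_p\cong\overline{aA}$. Then $u_i^*u_j=p_{ij}$. So the row $r_n=(u_1,\dots,u_n)$ satisfies $r_n^*r_n=1_np1_n$. Choose a row $y_n\in M_{1,n}(B)$ with $\|y_n-r_n\|<\gamma$.

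Let $z=qw^{1/2}\in B\otimes\mathcal K$ and $\eta_n=\|z-1_nz\|$, so that $\eta_n\to0$. Represent $C$ faithfully on $H$. For $\xi\in H\otimes\ell^2$, the vector $z\xi$ lies in the range of $q$, so $\|pz\xi\|\ge\sqrt{1-\gamma^2}\,\|z\xi\|$. Hence
$$\|y_nz\xi\|\ge\|p1_nz\xi\|-\gamma\|z\xi\|\ge\delta\|z\xi\|-\eta_n\|\xi\| .$$
It follows that
$$\delta^2z^*z\le2z^*y_n^*y_nz+2\eta_n^2 .$$
For positive $x,y$, an inequality $x\le y+\varepsilon$ implies $(x-\varepsilon)_+^3\le(x-\varepsilon)_+\,y\,(x-\varepsilon)_+$, and so $(x-\varepsilon)_+\precsim y$. Thus, given $\varepsilon>0$, for large $n$ we have
$$(z^*z-\varepsilon)_+\precsim y_n^*y_n\precsim y_ny_n^*\in B_+ .$$
Therefore $\langle q\rangle=\langle z^*z\rangle\in\Sigma(B)$.

**Step 5: sharpness.**

The algebras $\mathbb C1\subset\mathbb C^2$ have a common unit, complete distance $1$, and different Cuntz semigroups. So (I) is optimal.

For (II), let $p,q\in M_2$ be rank-one projections whose ranges meet at angle $\pi/6$. Let $D_p$ and $D_q$ be the maximal abelian subalgebras containing them. Inside $C([0,1],M_2)$, put
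$$A=\{x\in C([0,1],D_p):x(0),x(1)\in\mathbb Cp\},$$
$$B=\{y\in C([0,1],D_q):y(0)\in\mathbb Cq,\ y(1)\in\mathbb C(1-q)\}.$$

The fibres of $A$ and $B$ over each point are at complete distance at most $\sqrt3/2$. At the endpoints, this follows from $\|p-q\|=1/2$ and $\|p-(1-q)\|=\sqrt3/2$. In the interior, a contraction $x=x_1\otimes p+x_2\otimes(1-p)\in M_n\otimes D_p$ differs from the contraction $qxq+(1-q)x(1-q)\in M_n\otimes D_q$ by
$$\|x_1-x_2\|\,\|qp(1-q)\|\le\sqrt3/2,$$
and the same holds with $p$ and $q$ interchanged. The endpoint fibres are contained in the interior fibres, so a partition of unity gives $d_{cb}(A,B)\le\sqrt3/2$.

The algebra $A$ contains a non-zero projection, so $\mathrm{Cu}(A)$ has a non-zero element $x$ with $x\ll x$. On the other hand, $B\cong C_0(Y)$ with $Y=[0,1)\sqcup(0,1]$. If $\langle b\rangle\ll\langle b\rangle$ in $\mathrm{Cu}(B)$, then $b\precsim(b-\varepsilon)_+$ for some $\varepsilon>0$. The set $\{y:b(y)\ne0\}=\{y:\|b(y)\|\ge\varepsilon\}$ is then compact and open in $Y$, hence empty. Thus $\mathrm{Cu}(A)\not\cong\mathrm{Cu}(B)$. ∎

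## 6. Proof of Theorem B

We use the Hjelmborg–Rørdam criterion [HR], in the form given in [OPR, Lemma 5.4] and used in [PTWW]:

> Let $c$ be a strictly positive element of $B$. Then $B$ is stable if and only if, for each $\varepsilon>0$, there is $b\in B_+$ with $b\perp(c-\varepsilon)_+$ and $(c-\varepsilon)_+\precsim b$.

Put $b_0=(c-\varepsilon)_+$. Choose positive contractions $b_1,b_2\in C^*(c)$ with $b_1b_0=b_0$ and $b_2b_1=b_1$.

Choose $\gamma>d(A,B)$ and $\beta>0$ with $\delta:=1-\beta^2-\gamma>0$. Under the first hypothesis we can and do take $\beta=\gamma$. Under the second we take $\gamma<1$ and $\beta$ small.

Write $A=A'\otimes\mathcal K$. Then $A$ has an approximate unit of positive contractions of the form $e=e'\otimes1_n$. Under either hypothesis, one of these satisfies
$$\|(1-e)^{1/2}b_2\|<\beta .$$
Choose $v\in\mathcal K$ with $v^*v=1_n\perp vv^*$, and put $r=(e')^{1/2}\otimes v\in A$. Then $r^*r=e$ and $er=0$. Choose $y\in B$ with $\|y-r\|<\gamma$.

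Represent $C$ faithfully on $H$, and let $g$ be the projection onto $\ker(1-b_2)$. Then $gb_1=b_1$ and $\|(1-e)^{1/2}g\|<\beta$. For $\xi\in gH$ we have
$$\|r\xi\|^2=\langle e\xi,\xi\rangle\ge(1-\beta^2)\|\xi\|^2,\qquad\|gr\xi\|=\|g(1-e)^{1/2}r\xi\|\le\beta\|r\xi\| .$$
Thus $\|(1-g)r\xi\|\ge(1-\beta^2)\|\xi\|$, and so
$$\|(1-b_1)y\xi\|\ge\|(1-g)y\xi\|\ge\delta\|\xi\| .$$

Let $x=(1-b_1)yb_0^{1/2}\in B$. The range of $b_0^{1/2}$ lies in $gH$, so $x^*x\ge\delta^2b_0$. Also $b_0x=0$. Hence $b=xx^*$ satisfies $b\perp b_0$ and $b_0\precsim b$. ∎

## 7. Proof of Theorem C

We first construct two close subalgebras of a quotient, one with exact preimage and one with non-exact preimage. We then make the examples simple without increasing the distance.

The deformation in §7.1 integrates the derivation $s_j\otimes1\mapsto P\otimes s_j$ studied by Pisier [Pi]. It is a Fock space analogue of the Pytlik–Szwarc deformation [PS]. The latter is used in [O3], with a similar norm estimate and a similar comparison of $tn$ with $\sqrt n$. Testing exactness against conjugate matrices is a familiar device; see [JP, HT].

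### 7.1. A small deformation of a semicircular system

Let $F$ be the Hilbert space with orthonormal basis $(\delta_\mu)$ indexed by the finite words in the alphabet $\mathbb N$. Define isometries $\ell_j$ by $\ell_j\delta_\mu=\delta_{j\mu}$. Let $P$ be the projection onto $\mathbb C\delta_\emptyset$, and let $\omega$ be the vector state of $\delta_\emptyset$. Put
$$s_j=\ell_j+\ell_j^*,\qquad D=C^*(1,s_1,s_2,\dots),\qquad\mathcal T=C^*(\ell_1,\ell_2,\dots)+\mathcal K(F).$$
The algebra $\mathcal T$ contains $D$. It is nuclear, being an extension of $\mathcal O_\infty$ by the compact operators.

For $0\le t\le\frac12$, put $c=\sqrt{1-t^2}$ and
$$m_j=\ell_j(1-(1-c)P),\qquad a_j=m_j+m_j^*\in\mathcal T .$$
Note that $\|a_j\|\le2$ and $\omega(a_j)=0$.

**Lemma 7.1.** *There is a unitary $U_t$ on $F\otimes F$ with $\|U_t-1\|\le7t/2$ and*
$$U_t(s_j\otimes1)U_t^*=a_j\otimes1+tP\otimes s_j\qquad(j\in\mathbb N).$$

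*Proof.* For a word $\sigma$ of length $k$, let $H_\sigma$ be the span of the vectors $\delta_\mu\otimes\delta_\nu$ with $\mu\nu=\sigma$. Label these vectors $e_0,\dots,e_k$ according to the length of $\nu$. Then $F\otimes F=\bigoplus_\sigma H_\sigma$.

The operator $\ell_j\otimes1$ maps $H_\sigma$ into $H_{j\sigma}$ by $e_i\mapsto e_i$. The operator
$$L_j=m_j\otimes1+tP\otimes\ell_j$$
maps $H_\sigma$ into $H_{j\sigma}$ by $e_i\mapsto e_i$ for $i<k$, and $e_k\mapsto ce_k+te_{k+1}$.

Let $R_i$ be the rotation
$$e_{i-1}\mapsto ce_{i-1}+te_i,\qquad e_i\mapsto-te_{i-1}+ce_i,$$
fixing the other basis vectors. Let $U_t$ act on $H_\sigma$ as $u_k=R_k\cdots R_1$, with $u_0=1$. On $H_\sigma$ we have $L_j=R_{k+1}(\ell_j\otimes1)$. Hence $U_t(\ell_j\otimes1)=L_jU_t$, which gives the stated identity.

To estimate $u_k-1$, put
$$v_i=R_k\cdots R_{i+1}e_i=c\sum_{l=i}^{k-1}t^{l-i}e_l+t^{k-i}e_k .$$
Then $u_ke_0=v_0$, and $u_ke_i=-te_{i-1}+cv_i$ for $i\ge1$. So the diagonal entries of $u_k$ lie in $[1-t^2,1]$. The first superdiagonal has entries $-t$, and the higher ones vanish. The entries on the $l$th subdiagonal have modulus at most $t^l$. Summing over the diagonals gives
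$$\|u_k-1\|\le t^2+t+\frac t{1-t}\le\frac{7t}2 .\qquad∎$$

Thus $D_t=U_t(D\otimes1)U_t^*$ is a unital subalgebra of $\mathcal T\otimes D$. We have $D_0=D\otimes1$ and $d_{cb}(D_0,D_t)\le7t$.

### 7.2. Exact and non-exact preimages

We use the theorem of Haagerup and Thorbjørnsen [HT] that independent normalised GUE matrices almost surely converge strongly to a free semicircular system. Together with the law of large numbers, it provides self-adjoint matrices $X_j^{(k)}\in M_k$, for $j,k\in\mathbb N$, such that
$$\lim_k\|f(X_1^{(k)},\dots,X_n^{(k)})\|=\|f(s_1,\dots,s_n)\|,\qquad\lim_k\operatorname{tr}_k\big((X_j^{(k)})^2\big)=1 \tag{7.1}$$
for all $n,j$ and all non-commutative polynomials $f$. Here $\operatorname{tr}_k$ is the normalised trace.

After changing finitely many terms for each $j$, we may assume that $\|X_j^{(k)}\|\le3$ for all $j,k$. The entrywise complex conjugates $\bar X_j^{(k)}$ also satisfy (7.1), because the $s_j$ have real matrix entries.

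Put $X_j=(X_j^{(k)})_k\in\prod_kM_k$, and let $I=\bigoplus_kM_k$ be the ideal of null sequences. Define
$$G=C^*(1,I,X_1,X_2,\dots),\qquad\bar G=C^*(1,I,\bar X_1,\bar X_2,\dots).$$
By (7.1), $G/I\cong D\cong\bar G/I$, with $X_j$ and $\bar X_j$ both mapping to $s_j$.

Let $Z=\mathcal T\otimes G$, and let $\pi:Z\to\mathcal T\otimes D$ be the quotient map. Since $\mathcal T$ is nuclear, $\ker\pi=\mathcal T\otimes I$. Define separable unital C\*-algebras
$$B_t=\pi^{-1}(D_t)\subset Z .$$

**Proposition 7.2.** *We have $d_{cb}(B_0,B_t)\le7t$. The algebra $B_0$ is exact, and $B_t$ is not exact for $t>0$.*

*Proof.* The distance estimate follows from Lemma 2.2 with $J=\ker\pi$. The algebra $B_0=\mathcal T\otimes I+D\otimes1$ is contained in the nuclear algebra $\mathcal T\otimes(I+\mathbb C1)$, so it is exact.

Suppose that $B_t$ is exact. By Lemma 7.1, it contains the self-adjoint elements
$$b_j=a_j\otimes1+tP\otimes X_j,\qquad\|b_j\|\le4 .$$
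Exactness gives $(B_t\otimes\bar G)/(B_t\otimes I)=B_t\otimes D$. Apply this to the element $\sum_{j\le n}b_j\otimes\bar X_j$. Since $\ell_i^*\ell_j=\delta_{ij}1$, we obtain
$$\limsup_k\Big\|\sum_{j\le n}b_j\otimes\bar X_j^{(k)}\Big\|\le\Big\|\sum_{j\le n}b_j\otimes s_j\Big\|\le2\Big\|\sum_{j\le n}b_j\otimes\ell_j\Big\|=2\Big\|\sum_{j\le n}b_j^2\Big\|^{1/2}\le8\sqrt n .$$

On the other hand, the unital completely positive map $\omega\otimes\mathrm{ev}_k:Z\to M_k$ sends $b_j$ to $tX_j^{(k)}$. Applying this map and then the vector state of $k^{-1/2}\sum_ie_i\otimes e_i$ gives
$$\Big\|\sum_{j\le n}b_j\otimes\bar X_j^{(k)}\Big\|\ge t\Big\|\sum_{j\le n}X_j^{(k)}\otimes\bar X_j^{(k)}\Big\|\ge t\sum_{j\le n}\operatorname{tr}_k\big((X_j^{(k)})^2\big).$$
The right side tends to $tn$ as $k\to\infty$. So $tn\le8\sqrt n$ for every $n$, and hence $t=0$. ∎

### 7.3. Simple examples

Represent $Z$ faithfully and unitally on a separable Hilbert space $H$, with $Z\cap\mathcal K(H)=0$. On $\mathcal H=\bigoplus_{k\ge1}H^{\otimes k}$, let $\rho(z)$ be $z$ acting on the first tensor factor. For $\xi\in H$, put $S_\xi\zeta=\xi\otimes\zeta$. Then
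$$S_\eta^*S_\xi=\langle\xi,\eta\rangle1,\qquad\rho(z)S_\xi=S_{z\xi}. \tag{7.2}$$
For a C\*-subalgebra $B\subset Z$ containing $1_Z$, put
$$\mathcal O(B)=C^*\big(\rho(B),\ S_\xi:\xi\in H\big).$$
This is the Toeplitz–Pimsner algebra of the $B$-correspondence $H\otimes B$, on which $B$ acts from the left through $H$. It appears here in its Fock representation induced by $B\subset B(H)$. We use two known results.

* (Kumjian [Ku].) If $B\subset B(H)$ is separable and unital, $H$ is separable, and $B\cap\mathcal K(H)=0$, then this Toeplitz–Pimsner algebra coincides with the Cuntz–Pimsner algebra, and it is simple and purely infinite.
* (Katsura [Ka, Theorem 7.1].) A Toeplitz–Pimsner algebra is exact if and only if its coefficient algebra is exact.

**Lemma 7.3.** *For C\*-subalgebras $B,B'\subset Z$ containing $1_Z$, we have $d_{cb}(\mathcal O(B),\mathcal O(B'))\le d_{cb}(B,B')$.*

*Proof.* By (7.2), $\mathcal O(B)$ is the closed span of the words
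$$S_{\xi_1}\cdots S_{\xi_k}\,\rho(b)\,S_{\eta_l}^*\cdots S_{\eta_1}^* .$$
Let $\mathcal F_n(B)$ be the closed span of the words with $k=l\le n$, and let $\mathcal F(B)=\overline{\bigcup_n\mathcal F_n(B)}$. Then $\mathcal F(B)$ is the fixed-point algebra of the gauge action $\alpha$ of $\mathbb T$, which fixes $\rho(Z)$ and satisfies $\alpha_\lambda(S_\xi)=\lambda S_\xi$.

We have $\mathcal F_0(B)=\rho(B)$ and $\mathcal F_{n+1}(B)=\rho(B)+J_n(B)$, where
$$J_n(B)=\overline{\operatorname{span}}\{S_\xi xS_\eta^*:x\in\mathcal F_n(B),\ \xi,\eta\in H\}\cong\mathcal K(H)\otimes\mathcal F_n(B).$$
The ideal $J_n(B)$ is the kernel of restriction to the summand $H\subset\mathcal H$, and the quotient is $B$. These identifications are compatible with the inclusion $B\subset Z$. Also $J_n(B)$ is non-degenerate in $J_n(Z)$, since it contains $\mathcal K(H)\otimes1$.

By Lemma 2.2 and induction, $d_{cb}(\mathcal F_n(B),\mathcal F_n(B'))\le d_{cb}(B,B')$ for all $n$. Hence
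$$d_{cb}(\mathcal F(B),\mathcal F(B'))\le d_{cb}(B,B'). \tag{7.3}$$

Fix a unit vector $\xi\in H$, and let $S=S_\xi$, an isometry. For $x\in\mathcal O(Z)$, put $x_k=\int_{\mathbb T}\lambda^{-k}\alpha_\lambda(x)\,d\lambda$. Define
$$\Theta_N:\mathcal O(Z)\to M_N(\mathcal F(Z)),\qquad\Theta_N(x)=\big(S^ix_{j-i}S^{*j}\big)_{0\le i,j<N},$$
$$\Psi_N:M_N(\mathcal F(Z))\to\mathcal O(Z),\qquad\Psi_N(y)=\frac1N\sum_{i,j}S^{*i}y_{ij}S^j .$$
The map $\Psi_N$ is unital and completely positive. So is the map
$$x\mapsto(x_{j-i})_{i,j}=\int_{\mathbb T}(\lambda^{i-j})_{i,j}\otimes\alpha_\lambda(x)\,d\lambda,$$
and therefore $\Theta_N$ is completely contractive. Moreover $\Psi_N\Theta_N(x)$ is a Fejér mean of $x$, so it converges to $x$.

Now let $x\in M_m(\mathcal O(B))$ be a contraction, and let $\gamma>d_{cb}(B,B')$. Applying $\Theta_N$ entrywise gives a contraction in $M_{mN}(\mathcal F(B))$. By (7.3), it is within $\gamma$ of a contraction $y\in M_{mN}(\mathcal F(B'))$. Then $\Psi_N(y)$ is a contraction in $M_m(\mathcal O(B'))$ within $\gamma$ of $\Psi_N\Theta_N(x)$. Let $N\to\infty$ and use symmetry. ∎

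*Proof of Theorem C.* Put $A_t=\mathcal O(B_t)\subset B(\mathcal H)$. These algebras are separable and contain the identity. They are simple and purely infinite by Kumjian's theorem. Proposition 7.2 and Lemma 7.3 give $d_{cb}(A_0,A_t)\le7t$. By Proposition 7.2 and Katsura's theorem, $A_t$ is exact if and only if $t=0$. The last assertion follows because exactness passes to subalgebras and is invariant under Morita equivalence. ∎
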